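\documentclass[a4paper,12pt]{amsart}
\usepackage{hyperref,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Integrable flows with two separatrix chains]
{Integrable geodesic flows with two separatrix chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that the geodesic flow of a Riemannian 2-torus has a non-constant
integral which is analytic in momenta. Bialy showed that its phase portrait
has finitely many separatrix chains, and by Hopf's theorem it has none only
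when the metric is flat. We settle the next case: if there are exactly two
chains, then the metric is rotationally symmetric. The integral is not assumed
to be polynomial or non-degenerate, and the metric is not assumed to be close
to a known example. It follows that hidden analytic circle symmetries are
isometries, and that analytic tori of revolution are recognized by the analytic
orbit equivalence class of their flow. The proof continues the invariant tori
to complex values of the action.
\end{abstract}

\maketitle

\section{Introduction}

Consider a smooth Riemannian metric $g$ on the 2-torus and its geodesic flow on
the unit circle bundle $T_1\T^2$. We work in isothermal coordinates:
\[
\T^2=\C/\Lambda,\qquad z=x+iy,\qquad g=e^{2\sigma}(dx^2+dy^2).
\]
A unit vector is given by its base point $z$ and its angle $\phi$. The metric
is \emph{rotationally symmetric} if $\sigma$ is constant on the lines parallel
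to some non-zero $h\in\Lambda$. The momentum $p(h)$ is then a first integral.
Our subject is the converse problem of recovering the symmetry from an integral
of unknown form.

\begin{definition}
A smooth function $F:T_1\T^2\to\R$ is \emph{analytic in momenta} if for some
$r>0$ it extends to a smooth function on $\T^2\times\{|\im\phi|<r\}$ which is
holomorphic in $\phi$.
\end{definition}

This holds if $g$ and $F$ are real-analytic, and also if $F$ is polynomial in
momenta with smooth coefficients. On surfaces of higher genus such integrals
are constant, by the work of Kozlov \cite{Koz} and Bialy \cite{B}. On the torus
Bialy described their phase portraits. A \emph{separatrix chain} of primitive
class $h\in\Lambda$ is the closed region between two different invariant
Lipschitz sections of $T_1\T^2$ whose intersection is the union of the shortest
closed orbits of class $h$.

\begin{theorem}[{\cite[Theorem 1.10, Corollary 1.11]{B}}]\label{bialy}
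Let the flow have a non-constant integral analytic in momenta. Then the number
of separatrix chains is finite. Their complement is $C^0$-foliated by invariant
sections, and no other invariant section meets this complement.
\end{theorem}

The chains come in pairs of opposite classes. They correspond to the corners of
the unit ball of the stable norm on $H_1(\T^2;\R)$, see \cite{Ban}. If there
are no chains, the metric is flat by Hopf's theorem \cite{Hopf}. As observed in
\cite{B}, a non-flat rotationally symmetric metric has two chains, and a general
Liouville metric has four. Our main result is the converse to the first of these
observations.

\begin{theorem}\label{main}
Suppose that the geodesic flow of a smooth metric on $\T^2$ has a non-constant
integral analytic in momenta, and exactly two separatrix chains, of classes
$\pm h$. Then $\sigma$ is constant on the lines parallel to $h$.
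\end{theorem}

Thus a metric with such an integral is rotationally symmetric if and only if
its stable norm has at most one pair of corners. Nothing is assumed about the
dynamics inside the chains, and the closed geodesics may be degenerate.

The next three statements do not mention chains.

\begin{corollary}\label{circle}
Let $I$ be a first integral on $T^*\T^2\setminus0$, homogeneous of degree one
and analytic in momenta. Suppose that its Hamiltonian flow is a non-trivial
action of $\R/\Z$. Then $I=p(k)$, where $k\in\Lambda$ is a Killing field.
\end{corollary}

\begin{corollary}\label{conj}
Let $g$ and $g_0$ be real-analytic metrics on $\T^2$, and let $g_0$ be
rotationally symmetric. If a real-analytic diffeomorphism takes the orbits of
the geodesic flow of $g_0$ to those of $g$, then $g$ is rotationally symmetric.
\end{corollary}

\begin{corollary}\label{four}
If a real-analytic metric on $\T^2$ is not rotationally symmetric, then every
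real-analytic integral has at least four critical points on every fibre of
$T_1\T^2$.
\end{corollary}

The classification of integrable metrics on the torus is an old problem, see
\cite{BKF,BuM}. The published rigidity results known to us either concern
polynomial integrals or are perturbative. Quadratic integrals are classified in
\cite{Kol}. Higher degrees were treated for trigonometric polynomial conformal
factors in \cite{KD}, and for degrees three and four under additional
assumptions in \cite{BM}. Deformations of Liouville metrics were studied in
\cite{Hen}. Integrability on a part of the phase space does not force the
Liouville form \cite{CK}. For flat tori, rigidity under conjugacy of the flow is
a case of \cite{CrK}. Theorem \ref{main} is a global statement about arbitrary
analytic integrals. It does not solve the whole classification problem, since
we are not able to treat four or more chains. The obstacle is explained in
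Section \ref{remarks}.

The method is to allow complex angles. The invariant sections form two
one-parameter families, which we parametrize by their action $E$ along $h$. We
show that they continue to all non-real $E$ as complex solutions of the eikonal
equation. The symmetric functions of the two continuations turn out to be
entire in $E$, and Liouville's theorem produces Clairaut's integral.

Complex solutions of this kind are holomorphic curves in the twistor space of
the surface. This space was used by LeBrun and Mason for Zoll metrics \cite{LM},
by Mettler for Weyl connections \cite{Met}, and by Bohr and Paternain for
transport equations \cite{BoP}. The scalar form \eqref{scalar} of the complex
eikonal equation is in \cite{MT}. Complex invariant tori occur for polynomial
integrals in \cite{BM}, and complex rotation numbers of circle maps \cite{BG}
give a similar picture. What we add is a way to keep the curves off the real
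phase space while they are continued through a chain.

Section \ref{real} collects the facts on real invariant tori. Complex tori are
introduced in Section \ref{complex}, and their boundary values are studied in
Section \ref{boundary}. Theorem \ref{main} and the corollaries are proved in
Section \ref{proofs}.

\section{Minimal geodesics and real tori}\label{real}

Up to a time change, the geodesic flow is generated by
\[
X=\cos\phi\,\partial_x+\sin\phi\,\partial_y
+(\sigma_y\cos\phi-\sigma_x\sin\phi)\,\partial_\phi .
\]
To a function $\phi:\T^2\to\C/2\pi\Z$ we attach the 1-form
\[
\alpha_\phi=e^\sigma(\cos\phi\,dx+\sin\phi\,dy).
\]
For smooth $\phi$, this form is closed if and only if
\begin{equation}\label{eq}
\phi_x\cos\phi+\phi_y\sin\phi=\sigma_y\cos\phi-\sigma_x\sin\phi .
\end{equation}
So an invariant Lipschitz section has a closed form. Conversely, if $\phi$ is
real and continuous and $\alpha_\phi$ is closed in the sense of distributions,
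then the graph of $\phi$ is invariant. Indeed, the integral curves of this
direction field are calibrated by $\alpha_\phi$, hence are geodesics.

Until the end of the proof of Theorem \ref{main} we keep its assumptions. The
integral is denoted by $F$; the identity $XF=0$ holds for $|\im\phi|<r$.
Regular and critical values always refer to the real function on $T_1\T^2$. Let
$\gamma_0$ be a shortest closed geodesic of class $h$, and let $\ell$ be its
length. The \emph{action} of $\phi$ is the period $E=\oint_h\alpha_\phi$. The
sections in Theorem \ref{bialy} will be called \emph{leaves}.

\begin{theorem}\label{leaves}
{\rm 1.} The leaves form two continuous families $\phi_\pm(\cdot,E)$, indexed
by the action $E\in(-\ell,\ell)$. The angle $\phi_+$ increases with $E$, and
$\phi_-$ decreases.

{\rm 2.} Any other continuous invariant section has action $\pm\ell$, and over
$\gamma_0$ it equals $\pm\dot\gamma_0$.

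{\rm 3.} $F$ is constant on each leaf and on each boundary section of a chain.
\end{theorem}

\begin{proof}
In each fibre the two chains leave two arcs, which run from one chain to the
other in opposite senses. Over $\gamma_0$ the chains reduce to
$\pm\dot\gamma_0$. Together with Theorem \ref{bialy}, this gives the two
families and item 2.

The leaves are Lipschitz \cite[Theorem 2.4]{B}. Their cohomology classes lie on
the unit circle of the dual stable norm. Disjoint leaves have different classes,
because an exact form has a zero. A leaf has $|E|<\ell$, since equality would
force it to contain $\pm\dot\gamma_0$. The part $|E|<\ell$ of the dual circle
consists of two graphs over the $E$-axis, and item 1 follows.

A leaf with a closed orbit calibrates all the shortest closed geodesics of that
class, so it contains them. Hence only countably many leaves have closed orbits.
On any other leaf the flow has a unique minimal set, so $F$ is constant there.
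Item 3 follows by continuity.
\end{proof}

Write $w_\pm(E)$ for the value of $F$ on $\phi_\pm(\cdot,E)$. These functions
are not constant on any interval, for otherwise $F$ would be constant by
analyticity. In particular, $F$ is non-constant on every fibre.

\begin{lemma}\label{small}
For every $d>0$ there is $\eta>0$ with the following property. Let
$z\in\T^2$, and let $Y$ be a connected subset of $\{|\im\phi|\le r/2\}$ on which
$F(z,\cdot)$ has oscillation at most $2\eta$. Then $\operatorname{diam}Y<d$.
\end{lemma}

\begin{proof}
Otherwise a Hausdorff limit gives a non-trivial continuum in some fibre on
which $F$ is constant.
\end{proof}

The first assertion of the next lemma is the transversality property of
caustics due to Bialy and Polterovich, see \cite[Theorem 2.3]{B}.

\begin{lemma}\label{caustic}
Let $L$ be a component of a regular level of $F$. At a point of $L$ where
$F_\phi=0$ we have $XF_\phi\ne0$. If such a point exists, then the projection
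of $L$ misses $\gamma_0$.
\end{lemma}

\begin{proof}
At such a point the equation $XF=0$ and its $\phi$-derivative read
\[
F_x\cos\phi+F_y\sin\phi=0,\qquad XF_\phi=F_x\sin\phi-F_y\cos\phi .
\]
Since $dF\neq0$, we get $XF_\phi\ne0$. Over $\gamma_0$, every unit vector lies
on a leaf or on a boundary section of a chain. If $L$ meets such a section, it
contains it and hence equals it. A Lipschitz section has no vertical tangents,
so in that case $F_\phi\ne0$ on $L$.
\end{proof}

\section{Complex tori}\label{complex}

From now on $\delta=\im\phi$ and $\zeta=e^{i\phi}$, with the same indices as
$\phi$.

\begin{definition}
A \emph{solution} is a continuous function $\phi:\T^2\to\C/2\pi\Z$ with
$\delta\ge0$ for which $\alpha_\phi$ is closed. A \emph{complex torus} is a
smooth solution with $\delta>0$ everywhere.
\end{definition}

For $\im m>0$, the form $\omega_m=-\sin m\,dx+\cos m\,dy$ satisfies
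\[
\tfrac i2\,\omega_m\wedge\overline{\omega_m}
=\tfrac12\sinh(2\im m)\,dx\wedge dy>0 .
\]
So a smooth function $m$ with $\im m>0$ defines a complex structure for which
$\omega_m$ has type $(1,0)$. For two solutions we have
\begin{equation}\label{diff}
\alpha_\phi-\alpha_{\phi'}
=2e^\sigma\sin\tfrac{\phi-\phi'}2\;\omega_{(\phi+\phi')/2}.
\end{equation}
Where $\phi,\phi'$ are smooth and non-real, this closed form is therefore a
holomorphic differential. Complete $h$ to a positive basis of $\Lambda$, and let
$\tilde E$ be the period along the second vector. The bilinear relation for the
form \eqref{diff} is
\begin{equation}\label{bilinear}
\int_{\T^2}2e^{2\sigma}\Big|\sin\tfrac{\phi-\phi'}2\Big|^2
\sinh(\delta+\delta')\,dx\,dy
=\im\big(\overline{(E-E')}\,(\tilde E-\tilde E')\big).
\end{equation}
In particular, \emph{two solutions with the same action coincide wherever one
of them is not real.} Thus a complex torus is determined by its action. We
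denote it by $\phi_E$, and we let $D\subset\C$ be the set of actions which
occur. Time reversal, $\phi\mapsto\phi+\pi$, gives
\begin{equation}\label{reverse}
D=-D,\qquad \zeta_{-E}=-\zeta_E .
\end{equation}

\begin{lemma}\label{family}
{\rm 1.} $D$ is open, and $\phi_E(z)$ is smooth on $\T^2\times D$. For each
$z$, the map $E\mapsto\zeta_E(z)$ is holomorphic and injective.

{\rm 2.} $D$ contains all $E$ of large modulus, and, uniformly in $z$,
\begin{equation}\label{infinity}
\zeta_E(z)=\frac{h\,e^{\sigma(z)}}{2E}\big(1+O(E^{-2})\big),\qquad E\to\infty .
\end{equation}
Moreover, $\delta_E$ is uniformly bounded for $E$ in a bounded subset of $D$.

{\rm 3.} Let $E_n\in D$ be bounded, and let $\delta_{E_n}\ge\varepsilon>0$ on an
open set. Then a subsequence of $\phi_{E_n}$ converges in $C^\infty_{loc}$ on
this set. If the set is $\T^2$, every limit point of $E_n$ is in $D$.
\end{lemma}

\begin{proof}
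Put $a=\re\alpha_\phi$, and regard $a$ as a Euclidean vector. Then
$|a|=e^\sigma\cosh\delta$, and $\im\alpha_\phi$ is the rotation by $\pi/2$ of
$A(z,a)=\sqrt{|a|^2-e^{2\sigma}}\;a/|a|$. So complex tori correspond to the
closed real forms $a$ with $|a|>e^\sigma$ and
\begin{equation}\label{scalar}
\operatorname{div}A(z,a)=0 .
\end{equation}
The matrix $\partial A/\partial a$ is symmetric, with eigenvalues $\coth\delta$
and $\tanh\delta$.

1. Write $a=a_0+du$ with $a_0$ constant. The linearization of \eqref{scalar} in
$u$ is an elliptic operator in divergence form. It is invertible on H\"older
spaces of functions with zero mean. By the implicit function theorem, the complex
tori near a given one form a smooth family with parameter $a_0\in\R^2$.

A tangent vector to this family gives the closed form
$\dot\alpha=e^\sigma\dot\phi\,\omega_\phi$, which is a holomorphic differential
on an elliptic curve. By counting dimensions, every such differential occurs. A
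non-zero one has a non-zero period along $h$. Hence $E$ is a local coordinate on
the family, and $\dot\phi(z)$ depends complex-linearly on $\dot E$. Finally, the
differential \eqref{diff} either vanishes identically or has no zeros. This
gives injectivity.

2. We have $2\alpha_\phi=e^\sigma(\zeta^{-1}dz+\zeta\,d\bar z)$. With
$\zeta=t\,e^\sigma/f$, closedness means
\[
f_{\bar z}=t^2\,\partial_z(e^{2\sigma}/f).
\]
For small $t\in\C$, the implicit function theorem gives a solution
$f=1+O(t^2)$ of mean one, holomorphic in $t$. Its action is $h/(2t)+O(t)$, and
\eqref{infinity} follows. For every $R$, the tori with $|E|>R$ cover a punctured
neighbourhood of $\zeta=0$ in each fibre, of radius independent of $z$. By
injectivity, the tori with $|E|\le R$ avoid this neighbourhood.

3. Locally $a=du$. By the bounds on $\delta$, the function $u$ has bounded
gradient and satisfies a uniformly elliptic linear equation in two variables
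with bounded right-hand side. The interior $C^{1,\alpha}$ estimate
\cite[Theorem 12.4]{GT} and the Schauder estimates apply.
\end{proof}

The integral provides the first complex tori near the real phase space.

\begin{lemma}\label{start}
There is $E_1\in(-\ell,\ell)$ such that $\phi_\pm(z,E)$ extend holomorphically
to a disc around $E_1$. On its upper half $\phi_+$ is a complex torus, and on
its lower half $\phi_-$ is a complex torus.
\end{lemma}

\begin{proof}
By Sard's theorem, $w_+(E)$ is a regular value for an open dense set of $E$. The
corresponding leaf is then a component of a regular level, and $F_\phi\ne0$ on
it. Near this leaf the equation $F(z,\phi)=w$ defines a function $\phi(z,w)$,
holomorphic in $w$, which satisfies \eqref{eq}. For real $w$ we get distinct
leaves, so the action is a non-constant holomorphic function of $w$. Off a
discrete set we may use it as the parameter, and then $\partial_E\phi_+>0$. In
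the same way $\partial_E\phi_-<0$ on an open dense set. Take $E_1$ in both sets.
\end{proof}

\section{Boundary values of complex tori}\label{boundary}

A family of complex tori can end only by touching the real phase space. We
first consider touching along a regular level of $F$.

\begin{lemma}\label{touch}
Let $E_n\in D$ tend to $E'$, and let $\phi_{E_n}\to\phi'$ uniformly, where
$\phi'$ is real at some point. Suppose that on an open set containing
$\{\delta'=0\}$ we have $\delta_{E_n}\le r/2$ and $F(z,\phi_{E_n}(z))=w_n$,
where $w_n\to w'$. Then $w'$ is real. If $w'$ is a regular value, then $E'$ is
real too.
\end{lemma}

\begin{proof}
The first assertion is clear. Let $w'$ be regular. We claim that the graph of
$\phi'$ has a real point where $F_\phi\ne0$.

Suppose not, and let $v=(z_0,\phi'(z_0))$ be a real point of the graph. Near
$z_0$, subtract from the coordinate $\phi$ a real linear function of $z$, chosen
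so that $X$ is horizontal at $v$. At $v$ we have $d_zF\ne0$, $XF=0$ and
$XF_\phi\ne0$. Hence $z\mapsto(F,F_\phi)$ is a local diffeomorphism. The
functions $\re F$ and $\delta^{-1}\im F$ are smooth in $(z,\phi)$, and for
$\delta=0$ they equal $F$ and $F_\phi$. So near $v$ the equations
\[
\re F=w',\qquad \delta^{-1}\im F=0
\]
determine $z$ as a function of $\phi$. By our assumption the graph of $\phi'$
satisfies both equations, including at its real points. Therefore $\phi'$ is
injective near $z_0$. But it takes values in the closed upper half-plane and is
real at $z_0$. This contradicts invariance of domain, and the claim is proved.

Let $L$ be the component of the real level $F=w'$ through such a point. Let
$L^\circ$ be the component of $L\cap\{F_\phi\ne0\}$ containing the point. The
graph of $\phi'$ meets $L^\circ$ in a closed subset, which is also open by the
implicit function theorem. So the graph contains $L^\circ$. If $L^\circ=L$, then
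$\phi'$ is real everywhere and we are done.

Otherwise, by Lemma \ref{caustic}, $L^\circ$ is bounded by circles transverse to
$X$. Push one of them into $L^\circ$ by the flow, and let $\gamma$ be the
projection of the new circle. The curve $\gamma$ misses $\gamma_0$, so its class
is $jh$ for some $j\in\Z$. Near $\gamma$, let $\phi(z,w)$ be the root of $F=w$
which equals $\phi'$ for $w=w'$. Put $P(w)=\oint_\gamma\alpha_{\phi(\cdot,w)}$.
Then $P(w')$ is real, and by transversality
\[
P'(w')=\oint_\gamma e^\sigma F_\phi^{-1}\,\omega_{\phi'}\ne0 .
\]
For large $n$ we have $\phi_{E_n}=\phi(\cdot,w_n)$ near $\gamma$. Thus
$w_n\ne w'$ and $P(w_n)=jE_n$. Since $P$ is injective near $w'$, we have
$j\neq0$. Hence $E'=P(w')/j$ is real.
\end{proof}

Consider the real numbers which are centres of discs $B$ with
$B\setminus\R\subset D$. They form an open set, which contains $E_1$. Let $J$ be
its component through $E_1$, and let $\Omega$ be the union of such discs centred
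on $J$. For $E\in\Omega\setminus\R$ put
\begin{equation}\label{q}
q(z,E;\zeta)=\big(\zeta-\zeta_E(z)\big)
\Big(\zeta-1/\overline{\zeta_{\bar E}(z)}\Big)
=\zeta^2-c_1(z,E)\,\zeta+c_2(z,E).
\end{equation}

\begin{lemma}\label{pair}
{\rm 1.} The functions $c_1,c_2$ extend continuously to $\T^2\times\Omega$,
holomorphically in $E$.

{\rm 2.} $\phi_E(z)$ has continuous boundary values $\phi^+(z,E)$ and
$\phi^-(z,E)$ on $\T^2\times J$, from above and from below. At every point
$(z,E)$, either they are equal or both are real.

{\rm 3.} For $E\in J\cap(-\ell,\ell)$ we have $\phi^\pm=\phi_\pm$.
\end{lemma}

\begin{proof}
By Lemma \ref{family}, $\zeta_E^{\pm1}$ is bounded when $E$ is bounded. For each
$z$, the boundary values exist for almost every $E\in J$ by Fatou's theorem.
Apply \eqref{bilinear} to the actions $E\pm it$ and let $t\to0$. The right-hand
side is $O(t)$, so the alternative in item 2 holds for almost every $(z,E)$.

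The roots of $q$ tend to $\zeta^+,\,1/\overline{\zeta^-}$ from above, and to
$\zeta^-,\,1/\overline{\zeta^+}$ from below. In both cases of the alternative
these pairs agree. By Morera's theorem, $c_1$ and $c_2$ extend holomorphically
for almost every $z$. Cauchy's formula and dominated convergence give item 1 for
all $z$.

The cluster set of $\zeta_E(z)$ at a point of $\T^2\times J$, from one side, is
connected and consists of roots of $q$. So it is a single point. This proves
item 2.

The functions $\phi^\pm(\cdot,E)$ are solutions with action $E$. If $|E|<\ell$,
then \eqref{bilinear}, applied to them and to a leaf, shows that they are real.
So they are leaves, by Theorem \ref{leaves}. Item 3 follows from Lemma
\ref{start} and continuity.
\end{proof}

We say that there is a \emph{collision} at $(z,E)\in\T^2\times J$ if
$\phi^+(z,E)=\phi^-(z,E)$. Away from collisions, $\zeta^\pm$ are simple roots of
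$q$ on the unit circle. There $\phi^\pm$ are real and extend holomorphically in
$E$. Since $\delta_E>0$ off the real axis, we get
\begin{equation}\label{monotone}
\partial_E\phi^+>0,\qquad\partial_E\phi^-<0\qquad\text{away from collisions.}
\end{equation}

The following a priori estimate is the key point. After a collision over $z$,
the tori already constructed screen the whole real fibre over $z$ from all
other tori.

\begin{lemma}\label{screen}
Suppose that $J=(-s,s)$ with $\ell<s\le\infty$. Let $\tau\in J$ be the first
positive value at which there is a collision over $z$. Let $R\supset[-\tau,\tau]$
be an open rectangle with $\overline R\subset\Omega$. Then there are a
neighbourhood of $z$ and $\varepsilon>0$ such that $\delta_E\ge\varepsilon$ on
this neighbourhood for all $E\in D\setminus\overline R$.
\end{lemma}

\begin{proof}
By \eqref{reverse}, $-\tau$ is the first negative value with a collision over
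$z$. As $E$ runs over $[-\tau,\tau]$, the points $\zeta^\pm(z,E)$ start
together, move in opposite senses by \eqref{monotone}, and meet again. So they
cover the unit circle.

Thus, for every $\zeta$ with $|\zeta|=1$, the holomorphic function
$q(z,\cdot\,;\zeta)$ has a zero in $R$. It has no non-real zeros, so it is not
identically zero. By Hurwitz's theorem and compactness, $q(z',\cdot\,;\zeta')$
has a zero in $R$ for all $(z',\zeta')$ close to $\{z\}\times\{|\zeta|=1\}$. If
also $|\zeta'|<1$, this means that $\zeta'$ lies in the closure of
\[
\{\zeta_E(z'):E\in R\setminus\R\}.
\]
The map $E\mapsto\zeta_E(z')$ is open and injective on $D$. Hence it does not
take the value $\zeta'$ on $D\setminus\overline R$.
\end{proof}

\section{Proof of the main results}\label{proofs}

\begin{proposition}\label{cont}
$J=\R$.
\end{proposition}

\begin{proof}
Suppose that $s=\sup J$ is finite. We derive a contradiction in each of the
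following two cases:
\[
\text{(i) } s\le\ell;\qquad\qquad\text{(ii) } s>\ell\ \text{ and }\ J=(-s,s).
\]
This is enough. Excluding (i) gives $\sup J>\ell$, and replacing $h$ by $-h$
gives $\inf J<-\ell$. Then $0\in J$, so $J=-J$ by \eqref{reverse}, and we are in
case (ii).

Let $V$ be the set of $z$ over which there is no collision for $E\in[E_1,s)$. In
case (i), $V=\T^2$ by Lemma \ref{pair}. In case (ii), Lemma \ref{screen} applies
to every point outside $V$, with a rectangle whose closure avoids $s$.

If $V$ is empty, then $\delta_E$ is bounded below for all $E\in D$ in a disc
around $s$. By Lemma \ref{family}, $D$ contains this disc, which contradicts the
definition of $s$. So we may fix a point $z_1\in V$. We shall show that $D$
contains an upper half-disc centred at $s$. The same argument with $\phi^-$
gives a lower half-disc, and this is again a contradiction.

\smallskip
\emph{Step 1. Near $V$, the tori lie in levels of $F$.}
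Put $w(E)=F(z_1,\phi^+(z_1,E))$ for $E\in[E_1,s)$. The angles $\phi^\pm(z_1,E)$
move in opposite senses and do not meet. So they have limits as $E\uparrow s$,
and $w(E)$ has a limit $w^*$.

Fix $d<r/4$. If $s<\ell$, we also require that $2d$ be less than the distance
between the leaves $\phi_\pm(\cdot,s)$. Take $\eta$ from Lemma \ref{small}.
Choose $s'\in(E_1,s)$ such that $|w-w^*|<\eta$ on $[s',s)$. Let $U\supset V$ be
the open set of $z$ with no collision for $E\in[E_1,s']$. For $z\in U$, the
identity
\[
F(z,\phi^+(z,E))=w(E)
\]
holds near $E_1$ by Theorem \ref{leaves}. By analyticity it holds on a complex
neighbourhood of $[E_1,s']$.

For non-real $E\in D$ with $\delta_E(z_1)<r/2$, write
$w(E)=F(z_1,\phi_E(z_1))$. Let $N$ be the component of
\[
\{E\in D:\ \im E>0,\ \ \delta_E(z_1)<r/2,\ \ |w(E)-w^*|<\eta\}
\]
which contains the points just above $[s',s)$. We claim that
\begin{equation}\label{level}
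F(z,\phi_E(z))=w(E),\quad|\phi_E(z)-\phi^+(z,s')|<d
\qquad(z\in U,\ E\in N).
\end{equation}
To see this, follow a path from $s'$ into $N$. As long as $\delta_E(z)\le r/2$,
the identity persists by analytic continuation. Lemma \ref{small} then gives the
inequality, which in turn keeps $\delta_E(z)$ below $d$.

\smallskip
\emph{Step 2. Compactness.}
By Lemma \ref{screen}, there are an open set $U'\supset\T^2\setminus U$, a disc
$B$ centred at $s$, and $\varepsilon>0$ such that
\begin{equation}\label{away}
\delta_E\ge\varepsilon\quad\text{on }U'\qquad(E\in D\cap B).
\end{equation}
If $U=\T^2$, we take $U'$ empty. The functions $\phi_E$, $E\in N\cap B$, are
equicontinuous at each point of $U'$ by Lemma \ref{family}. They are also
equicontinuous at each $z_0\in U$. Indeed, by \eqref{level}, $\phi_E$ maps a
small disc around $z_0$ to a connected set on which $F(z_0,\cdot)$ has small
oscillation, and Lemma \ref{small} applies.

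So every sequence in $N\cap B$ has a subsequence along which $\phi_E$ converges
uniformly to a solution. We call it a \emph{limit solution}. It is smooth and
non-real on $U'$, and $F$ is constant on its graph over $U$.

Two limit solutions which agree on $U$ agree everywhere. This is because the
form \eqref{diff} is a holomorphic differential on $U'$, and every component of
$U'$ meets $U$.

\smallskip
\emph{Step 3. $w(E)\to w^*$ as $E\to s$ in $N$.}
Approaching $s$ very close to the interval $[s',s)$, we get a limit solution
$\phi^*$ with action $s$ on which $F=w^*$. Let $\phi'$ be any other limit
solution with action $s$. It suffices to show that $\phi'=\phi^*$ at one point
of $U$.

By \eqref{bilinear}, this holds unless both are real throughout $U$. In the
latter case $U$ has no boundary points, by \eqref{away}. So $U=\T^2$, and both
solutions are real invariant sections. By Theorem \ref{leaves}, either $s=\ell$
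and they agree over $\gamma_0$, or $s<\ell$ and both are leaves. In the second
case they are within $2d$ of each other by \eqref{level}, so they coincide.

We now shrink $B$ so that $|w-w^*|<\eta/2$ on $N\cap B$. Let $B^+$ be the open
upper half of $B$. A point of $B^+\cap D$ in the closure of $N$ then belongs to
$N$. So at a point of $B^+\cap\partial N$, every limit solution is real
somewhere, by Lemma \ref{family}. By Lemma \ref{touch} we conclude:
\begin{equation}\label{critical}
\text{all cluster values of $w$ at points of $B^+\cap\partial N$ are critical
values of $F$.}
\end{equation}

\smallskip
\emph{Step 4. $B^+\cap\partial N$ is empty.}
Suppose that $E_n\in N$ tend to $E'\in B^+\cap\partial N$. We may assume that
$\phi_{E_n}\to\phi'$ and $w(E_n)\to w'$. Fix a disc $B'$ around $E'$ with
closure in $B^+$. For small $\eta'>0$, let $W$ be the component of
$\{|F(z_1,\cdot)-w'|<\eta'\}$ which contains $\phi'(z_1)$. For large $n$, let
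$N_n$ be the component of $\{E\in N:\phi_E(z_1)\in W\}$ which contains $E_n$.

If $\eta'$ is small and $n$ is large, then $N_n\subset B'$. Otherwise there
would be paths in $N$, from points tending to $E'$ to the circle $\partial B'$,
along which the oscillation of $w$ tends to zero. By \eqref{level} and Lemma
\ref{small}, their two ends would give limit solutions which agree on $U$. By
Step 2 these solutions would be equal, although their actions differ.

Fix such $\eta'$ and $n$. Let $K$ be the set of $\phi\in\overline W$ for which
$F(z_1,\phi)$ is a critical value. By Sard's theorem, $K$ is a compact set of
zero length, so $W\setminus K$ is connected. The map $E\mapsto\phi_E(z_1)$ sends
$N_n$ conformally onto an open subset of $W$. By \eqref{critical}, the boundary
of this subset in $W$ lies in $K$. Hence the subset contains $W\setminus K$.

So, for each $z$, we can regard $\zeta_E(z)$ as a bounded holomorphic function
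on $W\setminus K$. By Painlev\'e's theorem it extends to $W$. Choose a small
circle around $\phi'(z_1)$ which misses $K$. On this circle
$|\zeta_E(z)|\le\kappa<1$ for all $z$, and the maximum principle gives the same
bound inside. By the injectivity in Lemma \ref{family}, the bound holds for every
complex torus whose value at $z_1$ lies inside the circle. Therefore
$|\zeta'|\le\kappa$ on $\T^2$. But $\phi'$ is real somewhere, which is a
contradiction.

Since $N$ meets $B^+$, we obtain $B^+\subset N\subset D$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A large real $E$ belongs to $D$, so at such $E$ there is a collision over every
point. By Proposition \ref{cont}, Lemma \ref{screen} applies to all $z$ with one
thin rectangle $R$, where $\overline R\subset\Omega$. Hence $\delta_E$ is bounded
below on $D\setminus\overline R$. By Lemma \ref{family}, $D$ contains the
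connected set $\C\setminus\overline R$. Therefore $D\supset\C\setminus\R$, and
the coefficients $c_1,c_2$ in \eqref{q} are entire functions of $E$.

By \eqref{infinity}, as $E\to\infty$,
\[
c_1=\frac{2E}{\bar h\,e^\sigma}+O(E^{-1}),\qquad
c_2=\frac h{\bar h}+O(E^{-2}).
\]
By Liouville's theorem both error terms vanish identically. The equation
$q(z,E;\zeta_E(z))=0$ now reads
\[
E=\tfrac12e^\sigma\big(h\,\zeta_E^{-1}+\bar h\,\zeta_E\big)=\alpha_{\phi_E}(h),
\]
where on the right $h$ is regarded as a constant vector field. So the closed
form $\alpha_{\phi_E}$ has constant pairing with $h$. By Cartan's formula it is
invariant under the translations along $h$. The sum of the squares of its two
components is $e^{2\sigma}$, so $\sigma$ is invariant as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{circle}]
The geodesic flow of a torus is not periodic, so $I$ is not constant on
$T_1\T^2$. By \cite[Theorem 1.6]{B}, some open subset of $T_1\T^2$ is filled by
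sections which are components of regular levels of $I$. The circle action
preserves each of them. It is non-trivial on one of them, since a circle action
which is trivial on an open set is trivial. A non-trivial circle action on a
2-torus has non-contractible orbits. Hence all orbits project to loops of one
class $k\ne0$.

The action preserves the Liouville form, so it permutes the shortest closed
geodesics of each class. Suppose that there is a chain of class $h$. The
shortest closed geodesics of this class are disjoint and do not fill the torus.
So they are parametrized by a proper closed subset of a circle, on which $\R/\Z$
must act trivially. Each of them is thus invariant, and $k$ is a multiple of
$h$.

It follows that there are at most two chains. By Theorem \ref{main} or by Hopf's
theorem, $k$ is a Killing field. By homogeneity, $I$ equals the integral of the
Liouville form over an orbit of the action. On a leaf this is the period
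$\oint_k\alpha_\phi$. It equals $p(k)$, because the integral $p(k)$ is constant
on the leaf. So $I=p(k)$ on an arc of every fibre, and by analyticity
everywhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
Clairaut's integral of $g_0$ is carried to a real-analytic integral of $g$. For
every primitive class, except possibly one opposite pair, the flow of $g_0$ has a
regular section filled by closed orbits of this class. Its image is an
incompressible regular torus. By the Birkhoff type theorem of Bialy and
Polterovich \cite[Theorem 2.4]{B}, the image is a section and consists of
minimal geodesics.

The original sections are mutually homotopic, so all the classes are transformed
by one automorphism of the lattice. Thus, for all primitive classes but at most
one pair, the shortest closed geodesics of $g$ fill the torus. Such a class has
no chain. Apply Theorem \ref{main} or Hopf's theorem.
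\end{proof}

\begin{proof}[Proof of Corollary \ref{four}]
We may assume that the integral $F$ is not constant. By Theorem \ref{main} and
Hopf's theorem there are at least four chains. Each meets a given fibre in a
closed interval, and $F$ has equal values at its ends. If the interval is not a
point, Rolle's theorem gives a critical point in it.

If the interval is a point, it lies on a shortest closed orbit. For an analytic
metric, the shortest closed geodesics of a given class either fill the torus or
are finite in number. In our case they are finite in number. Hence $dF=0$ along
this orbit, for otherwise the Hamiltonian flow of $F$ would move it through a
family of such orbits.
\end{proof}

\section{Remarks on flows with more chains}\label{remarks}

Section \ref{complex} uses the number of chains only to label the leaves. Lemma
\ref{touch} also has a general form: if complex tori touch the real phase space
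along a regular level of $F$, then their action along the class of some chain
becomes real.

The assumption of two chains is essential for Lemma \ref{screen}. By time
reversal, the collisions in the chains of classes $h$ and $-h$ happen over the
same points at the same time. A single collision therefore closes the whole
fibre. With a second pair of chains, a fibre may be closed in one pair and still
open in the other. A complex torus continued through the first pair could then
reach the real phase space inside the second, at a place where it is not known to
lie in a level of $F$. We have not been able to exclude this. In particular, we
do not know whether an analytic integral with exactly four chains forces the
metric to be Liouville.

\begin{thebibliography}{99}

\bibitem{Ban} V. Bangert, Geodesic rays, Busemann functions and monotone twist
maps, \emph{Calc. Var. Partial Differential Equations} 2 (1994), 49--63.

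\bibitem{B} M. Bialy, Integrable geodesic flows on surfaces, \emph{Geom. Funct.
Anal.} 20 (2010), 357--367. Statement numbers refer to the preprint of 2009.

\bibitem{BM} M. Bialy, A. Mironov, Cubic and quartic integrals for geodesic flow
on 2-torus via a system of the hydrodynamic type, \emph{Nonlinearity} 24 (2011),
3541--3554.

\bibitem{BoP} J. Bohr, G. Paternain, The transport Oka--Grauert principle for
simple surfaces, \emph{J. \'Ec. polytech. Math.} 10 (2023).

\bibitem{BKF} A. Bolsinov, V. Kozlov, A. Fomenko, The Maupertuis principle and
geodesic flows on the sphere arising from integrable cases in the dynamics of a
rigid body, \emph{Russian Math. Surveys} 50 (1995), 473--501.

\bibitem{BG} X. Buff, N. Goncharuk, Complex rotation numbers, \emph{J. Mod.
Dyn.} 9 (2015), 169--190.

\bibitem{BuM} K. Burns, V. Matveev, Open problems and questions about geodesics,
arXiv:1308.5417.

\bibitem{CK} L. Corsi, V. Kaloshin, A locally integrable non-Liouville analytic
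geodesic flow, preprint, 2018.

\bibitem{CrK} C. Croke, B. Kleiner, Conjugacy and rigidity for manifolds with a
parallel vector field, \emph{J. Differential Geom.} 39 (1994), 659--680.

\bibitem{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic Partial Differential
Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{Hen} J. Henheik, Deformational rigidity of integrable metrics on the
torus, \emph{Ergodic Theory Dynam. Systems} 45 (2025).

\bibitem{Hopf} E. Hopf, Closed surfaces without conjugate points, \emph{Proc.
Nat. Acad. Sci. USA} 34 (1948), 47--51.

\bibitem{Kol} V. Kolokoltsov, Geodesic flows on two-dimensional manifolds with an
additional first integral that is polynomial in the velocities, \emph{Math.
USSR-Izv.} 21 (1983), 291--306.

\bibitem{Koz} V. Kozlov, Topological obstacles to the integrability of natural
mechanical systems, \emph{Soviet Math. Dokl.} 20 (1979), 1413--1415.

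\bibitem{KD} V. Kozlov, N. Denisova, Polynomial integrals of geodesic flows on a
two-dimensional torus, \emph{Sb. Math.} 83 (1995), 469--481.

\bibitem{LM} C. LeBrun, L. Mason, Zoll manifolds and complex surfaces,
\emph{J. Differential Geom.} 61 (2002), 453--535.

\bibitem{MT} R. Magnanini, G. Talenti, On complex-valued solutions to a 2D
eikonal equation. Part one: qualitative properties, \emph{Contemp. Math.} 238
(1999), 203--229.

\bibitem{Met} T. Mettler, Weyl metrisability of two-dimensional projective
structures, \emph{Math. Proc. Cambridge Philos. Soc.} 156 (2014), 99--113.

\end{thebibliography}

\end{document}
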